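\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\def\EXP{{\mathbb E}}
\def\PROB{{\mathbb P}}
\def\T{{\mathbb T}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\bS{{\mathbb S}}
\def\cG{{\mathcal G}}
\def\cP{{\mathcal P}}
\def\eps{\varepsilon}
\def\vf{\varphi}
\def\Ent{\operatorname{Ent}}
\def\Var{\operatorname{Var}}

\title{Material lines and maximal entropy in stochastic dispersion.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the boundary of a planar set carried by a periodic incompressible
stochastic flow. The length of any material line grows at one exponential
rate, which is strictly larger than the Lyapunov exponent, and its logarithm
has Gaussian fluctuations. Up to a random factor, neither the length nor its
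distribution over the torus remembers the initial curve. Our main result is
that the flow has exactly one measure of maximal entropy, and that
intersections of material lines equidistribute to it. No uniform
hyperbolicity is assumed.
\end{abstract}

\maketitle

\section{Introduction.}

Hyperbolic theory attaches two natural statistics to a chaotic system. One
describes a typical initial point. The other gives equal weight to all
distinguishable orbits, and leads to the measure of maximal entropy of Bowen
and Margulis \cite{Bo,Ma}. In planar passive transport both are visible. The
first governs the transported substance, and the second should govern its
boundary. For stochastic flows the first is well understood. In this paper we
construct the second and prove that it is unique.

Let a spill $\Omega$ be carried by the flow $\vf_{s,t}$ of the equation
\begin{equation}\label{SF}
dx_t=X_0(x_t)\,dt+\sum_{k=1}^d X_k(x_t)\circ d\theta_k(t),\qquad x\in\R^2 .
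\end{equation}
Here the $X_k$ are $C^\infty$, $\Z^2$-periodic and divergence free, and
$\theta$ is a two-sided Brownian motion. We regard \eqref{SF} as a flow on
$\T^2$ and write $\vf_t=\vf_{0,t}$. Throughout we make the nondegeneracy
assumptions of Dolgopyat, Kaloshin and Koralov, recalled in
Section~\ref{asm}. They imply that the top Lyapunov exponent $\lambda_1$ is
positive.

The mass of the spill spreads diffusively \cite{DKK1}. Exceptional points
escape linearly \cite{CSS,SS}, form a set of full Hausdorff dimension
\cite{DKK3}, and trace out a limit shape \cite{DKK2}. Less is known about
the stretching of $\partial\Omega$, which is the first of the questions
listed in the introduction to \cite{DKK3} (see also \cite{CC}). Jensen's
inequality shows that the length grows at least at rate $\lambda_1$, and the
mean length can be studied through the one-point motion \cite{BS}. We shall
see that neither gives the true rate. Simulations of chaotic flows suggest
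that all material lines eventually arrange themselves in the same highly
nonuniform pattern \cite{AMC}. For the flow \eqref{SF} we prove that the
pattern is indeed independent of the line.

A \emph{curve} is a smooth immersed compact arc or loop, and $|\gamma|$ is
its length. From now on time is an integer.

\begin{theorem}\label{ThGrowth}
There are constants $h>\lambda_1$ and $\sigma>0$ such that for every curve
$\gamma$
\[
\frac{\ln|\vf_n\gamma|}{n}\to h\quad\text{almost surely},\qquad
\frac{\ln|\vf_n\gamma|-nh}{\sqrt n}\Rightarrow N(0,\sigma^2).
\]
\end{theorem}

Let $\bS$ be the unit tangent bundle of $\T^2$, with uniform probability
measure $d\xi=dx\,dv$. Put
\[
Z_n=\int_{\bS}|D\vf_n(x)v|\,d\xi .
\]
Let $\ell_\gamma$ be arclength on $\gamma$, lifted to $\bS$ with equal
weights on the two unit tangent vectors. We denote a realization of the
noise by $\omega$ and the unit time shift by $\tau$. Convergence of measures
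always refers to a metric for the weak topology.

\begin{theorem}\label{ThPattern}
There is a random probability measure $\nu_\omega$ on $\bS$, determined by
the noise before time $0$, such that for all curves $\gamma,\gamma'$ the
following limits hold in probability.

\noindent (a) The ratio $|\vf_n\gamma|/Z_n$ converges to a finite positive
random variable.

\noindent (b) The distance between $\ell_{\vf_n\gamma}/|\vf_n\gamma|$ and
$\nu_{\tau^n\omega}$ tends to zero.

\noindent (c) The number of intersections, counted with multiplicity,
satisfies
\[
\frac{Z_n\,\#(\vf_n\gamma\cap\gamma')}
{|\vf_n\gamma|\;|\vf_n^{-1}\gamma'|}\to\frac2\pi .
\]
\end{theorem}

An \emph{invariant measure} is a measurable family $\mu=(\mu_\omega)$ of
probability measures on $\T^2$ with
$(\vf_1)_*\mu_\omega=\mu_{\tau\omega}$ almost surely. It may depend on both
the past and the future of the noise. For a finite Borel partition $\cP$ let
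$\cP_{j,k}=\bigvee_{i=j}^k\vf_i^{-1}\cP$. The \emph{entropy} of $\mu$ is
\[
h_\mu=\sup_{\cP}\lim_{n\to\infty}\frac1n\,
\EXP\,\Ent_{\mu_\omega}(\cP_{0,n-1}),
\]
where $\Ent$ is Shannon entropy. By the variational principle \cite{KL},
$\sup_\mu h_\mu$ is the topological entropy of the flow.

\begin{theorem}[Main Result]\label{ThMain}
The topological entropy of the flow \eqref{SF} equals $h$, and exactly one
invariant measure $\mu$ has entropy $h$. It has the following properties.

\noindent (a) For all curves $\gamma,\gamma'$ the uniform distribution on
$\vf_{-n,0}\gamma\cap\vf_{0,m}^{-1}\gamma'$ converges in probability to
$\mu_\omega$ as $n,m\to\infty$.

\noindent (b) For continuous $u,u'$ the covariance of $u$ and
$u'\circ\vf_n$ under $\mu_\omega$ tends to zero in probability.

\noindent (c) Almost surely $\mu_\omega$ is singular with respect to area.
\end{theorem}

For a single $C^\infty$ diffeomorphism, entropy is tied to volume growth by
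the work of Przytycki, Yomdin, Newhouse and Kozlovski \cite{Pr,Yo,Ne1,Ko};
see \cite{Za} for recent results on surfaces. Newhouse \cite{Ne2} proved
that maximal measures exist. Buzzi, Crovisier and Sarig proved uniqueness for
transitive $C^\infty$ surface diffeomorphisms of positive entropy
\cite{BCS1}, and later obtained its statistical properties \cite{BCS2}.
Their proofs use countable Markov partitions.

For random maps, the link between volume growth and entropy goes back to
Kifer and Yomdin \cite{KY}. The uniqueness theorems we know of require
expansion or uniform hyperbolicity (see \cite{Ki,KL}). The mixing theorems of
\cite{DKK1,DD} need no uniform hyperbolicity, but they concern area, to which
$\mu$ is singular. Theorem~\ref{ThMain} is the counterpart of \cite{BCS1} for
stochastic flows. Its proof uses no symbolic dynamics.

\begin{remark}
The mean $\EXP Z_n$ is comparable to $e^{n\bar h}$, where $\bar h$ is the
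first moment Lyapunov exponent \cite{BS}. Theorems~\ref{ThGrowth} and
\ref{ThPattern}(a) give $\EXP Z_n\ge c\,e^{nh+\sqrt n}$. Hence
$\lambda_1<h<\bar h$.
\end{remark}

\begin{remark}
The argument is two-dimensional. It gives no rate of convergence in
Theorems~\ref{ThPattern} and \ref{ThMain}.
\end{remark}

\section{Nondegeneracy assumptions.}\label{asm}

We use the assumptions of \cite{DKK3}.

(A) The fields $X_1,\dots,X_d$ and their iterated brackets span $\R^2$ at
every point.

(B) The fields $(X_k(x),X_k(y))$, $1\le k\le d$, and their iterated brackets
span $\R^4$ whenever $x\ne y$ in $\T^2$.

(C) The fields induced on $\bS$ by $X_1,\dots,X_d$ and their iterated
brackets span the tangent space of $\bS$ at every point.

(D) Each of $X_0,\dots,X_d$ has zero mean. Thus $X_k$ has a periodic stream
function $H_k$, which we take to have zero mean.

For an area-preserving diffeomorphism $f$ and $\xi=(x,v)\in\bS$, put
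$J_f(\xi)=|Df(x)v|$. Let $\hat f$ be the induced map of $\bS$, and let
$Z(f)=\int J_f\,d\xi$. The matrices $Df(x)$ and $Df(x)^{-1}$ have the same
singular values, and $\hat f$ has Jacobian $J_f^{-2}$. Therefore
\begin{equation}\label{basic}
Z(f^{-1})=Z(f),\qquad \int J_f^{-2}d\xi=1,\qquad
\frac2\pi\le\frac{Z(f)}{\int\|Df(x)\|\,dx}\le1 .
\end{equation}
We write $f_k=\vf_{k,k+1}$, $J_{s,t}=J_{\vf_{s,t}}$ and
$Z_{s,t}=Z(\vf_{s,t})$. The symbol $\|Df\|$ without an argument is the
supremum norm. Positive constants $C,c$ may change from line to line.

We need three standard facts.

(F1) For each $r\ge1$ the variable $\|D^r\vf_1\|$ has moments of all orders
\cite{Ku}.

(F2) For each real $p$ there is a smooth kernel $q_p$ on $\bS\times\bS$ with
\[
\EXP\big(J_{0,1}(\xi)^pF(\hat\vf_1\xi)\big)
=\int q_p(\xi,\xi')F(\xi')\,d\xi' .
\]
This is H\"ormander's theorem \cite{Ho}, which applies by (C).

(F3) We have $\lambda_1>0$ \cite{Bx}. For every sufficiently small $p>0$
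there are $C,c$ such that $\EXP J_{0,n}(\xi)^{-p}\le Ce^{-cn}$ for all $\xi$
and $n$ \cite{BS}.

The inverse flow, run backward in time, solves \eqref{SF} with the fields
$-X_k$. So all estimates below also hold backward in time. We shall also use
the following consequence of the assumptions, proved in
Appendix~\ref{AppControl}.

\begin{proposition}\label{PrSupport}
Let $g$ be a composition of time one maps of Hamiltonian flows on $\T^2$ with
smooth periodic stream functions. Then $\vf_1$ lies in any given
$C^1$-neighborhood of $g$ with positive probability.
\end{proposition}

\section{Idea of the proof.}

\subsection{A model example}

Suppose that at each time a curve consisted of long strands running along
finitely many bands. Suppose also that the flow acted on the vector of
strand counts by independent positive matrices $M_k$. An intersection number
would then be a matrix element
$I(A,B)=\langle M_{n-1}\cdots M_0A,B\rangle$. Consider the cross-ratio
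\[
\frac{I(A^1,B^1)\,I(A^2,B^2)}{I(A^1,B^2)\,I(A^2,B^1)} .
\]
If the entries of just one factor $M_k$ are relatively close to those of a
positive rank one matrix, the cross-ratio is close to $1$, whatever the other
factors are. If such factors have positive probability, the product forgets
both boundary conditions. This is the classical setting of \cite{FK}.

\subsection{Difficulties in passing to the flow}

1. \emph{Folds.} The flow has no invariant cones, and a curve develops folds
on all scales. Its length is carried by atypical points, so the hyperbolic
times of \cite{DKK3}, which describe typical points, do not control it. We
use total curvature instead. Length is transported with the factor $J$ and
curvature with the factor $J^{-2}$, whose mean is bounded by \eqref{basic}.
Old folds are therefore negligible, and total curvature stays comparable to
length. This recalls the laminarity of currents in complex dynamics
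\cite{BLS}. Curvature along a typical trajectory of an isotropic flow was
studied in \cite{CL}.

2. \emph{A rank one factor.} A strong horizontal shear followed by a strong
vertical shear plays this role. A topological argument bounds the number of
intersections from below by a product. No deterministic upper bound exists.
However, the mean number of intersections is asymptotic to the mean of the
same product, and this forces the lower bound to be sharp.

3. \emph{Uniqueness.} We show that $\EXP\ln Z_n=nh+O(1)$. Because the error
is bounded, a law of large numbers on one long block yields an exponential
estimate for the length carried by atypical orbits. Another measure of
entropy $h$ would violate that estimate.

The paper is organized as follows. Sections~\ref{ScCurv} and \ref{ScShear}
carry out the first two steps. Theorems~\ref{ThPattern} and \ref{ThGrowth}
are proved in Sections~\ref{ScMemory} and \ref{ScGrowth}. We construct $\mu$
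in Section~\ref{ScMeasure}, bound its entropy in Section~\ref{ScEntropy}, and
prove uniqueness in Section~\ref{ScUnique}. Two auxiliary results are in the
Appendices.

\section{Families of curves. Control of the curvature.}\label{ScCurv}

A \emph{family} $A$ is a finite measure on the set of curves. A single curve
is a family, and families can be added. The length $|A|$ and the measure
$\ell_A$ are defined by integration, and
$\ell_{fA}=\hat f_*(J_f\ell_A)$. Put
\[
K(A)=\int\Big(1+|\gamma|+\int_\gamma|\kappa|\,ds\Big)dA(\gamma),\qquad
R(A)=\frac{K(A)}{|A|},
\]
where $\kappa$ is the curvature. We consider only families with
$R(A)<\infty$, and write $A_n=\vf_nA$. The \emph{intersection number} is
\[
I(A,B)=\iint\#\{(s,s'):\gamma(s)=\gamma'(s')\}\,dA(\gamma)\,dB(\gamma').
\]
It is bilinear, and $I(fA,fB)=I(A,B)$.

Let $B$ be a family of straight segments of a fixed length, whose centers
and directions have a continuous density on $\bS$. Then $\ell_B$ has a
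continuous density $p$, and the area formula gives
\begin{equation}\label{crofton}
I(A,B)=\int F_B\,d\ell_A,\qquad F_B(x,v)=\int p(x,w)\,|v\wedge w|\,dw .
\end{equation}
The functions $F_B$ span a dense subspace of the continuous functions that
are even in $v$. Indeed, with short segments $p$ approximates any nonnegative
even function, and no even Fourier coefficient of $|\sin|$ vanishes. Let $U$
be such a family with constant density and $|U|=\pi/2$. Then
\begin{equation}\label{U}
I(A,U)=|A|,\qquad |fU|=|f^{-1}U|=Z(f)\,|U| .
\end{equation}

By (F2), the measure $\EXP\ell_{A_1}$ has a density $p_A$ with
$\|p_A\|_{C^1}\le C|A|$.

\begin{lemma}\label{LmRice}
For all families $A$ and $B$,
\[
\EXP I(A_1,B)\le\iint p_A(x,v)\,|v\wedge w|\,dv\,d\ell_B(x,w)\le C|A||B| .
\]
\end{lemma}

\begin{proof}
It suffices to treat two curves $\gamma,\gamma'$. Map $(s,s')$ to the pair
formed by $\vf_1\gamma(s)-\gamma'(s')$ and the angle between the tangent
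lines. This is a random Lipschitz map into a three-dimensional torus, and
each of its values has a bounded density by (F2). Covering the parameters by
squares of side $\delta$, we see that it hits zero with probability at most
$\PROB\{\mathrm{Lip}>M\}+C\delta^{-2}(M\delta)^3$. So almost surely all
intersections are transversal. Similarly, none occurs at an endpoint.

Thus the intersection number is unchanged by small translations of
$\gamma'$. Its average over translations with a density $\rho$ equals
\[
\iint|v\wedge w|\,\rho(x-y)\,d\ell_{\vf_1\gamma}(x,v)\,d\ell_{\gamma'}(y,w).
\]
Take expectations, let $\rho$ concentrate at zero, and use Fatou's lemma.
\end{proof}

Put $\psi(t)=\sin2\pi t$, and write points of $\T^2$ as $(x,y)$ when
coordinates are needed. Define
\[
a(A)=\int_A|d\psi(y)|,\qquad b(A)=\int_A|d\psi(x)|,\qquad
R^*(A)=\frac{K(A)}{\min(a(A),b(A))} .
\]
Note that $1\le R\le2\pi R^*$.

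\begin{lemma}\label{LmCurv}
There is $\alpha\in(0,1/8]$ such that for all $A$ and all $n\ge1$ we have
$\EXP K(A_1)\le CK(A)$ and
\begin{gather}
\EXP\big(|A|/a(A_n)\big)^{2\alpha}+\EXP\big(|A|/b(A_n)\big)^{2\alpha}
\le Ce^{-cn},\label{neg}\\
\EXP R^*(A_n)^\alpha\le C+Ce^{-cn}R(A)^\alpha .\label{drift}
\end{gather}
\end{lemma}

\begin{proof}
Let $e(\xi)=|\psi'(y)v_2|$. The ratio $a(A_n)/|A|$ is the average of
$J_{0,n}\cdot e\circ\hat\vf_n$ with respect to $\ell_A/|A|$. By the
inequalities of Jensen and Cauchy--Schwarz, its moment of order $-2\alpha$ is
at most
\[
\sup_\xi\big(\EXP J_{0,n}(\xi)^{-4\alpha}\big)^{1/2}
\big(\EXP e(\hat\vf_n\xi)^{-4\alpha}\big)^{1/2}.
\]
For small $\alpha$ the first factor decays exponentially by (F3). The second
is bounded by (F2), since $e^{-1/2}$ is integrable. The same applies to $b$,
which proves \eqref{neg}.

If $f$ preserves area, the curvature of the image of a curve is
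\[
\kappa'=J_f^{-3}\big(\kappa+Df\,v\wedge D^2f(v,v)\big),
\]
and $ds'=J_f\,ds$. Iterating, we bound the total curvature of $A_n$ by
\[
\int_AJ_{0,n}^{-2}|\kappa|\,ds+
\sum_{k=0}^{n-1}\|Df_k\|\,\|D^2f_k\|\int J_{k,n}^{-2}\,d\ell_{A_k}.
\]
Apply (F2) with $p=-2$ to the first step, and \eqref{basic} to the remaining
steps. This gives $\EXP J_{k,n}(\xi)^{-2}\le C$ for all $k\le n$ and all
$\xi$. Now split $J_{k,n}$ at time $k+1$ and use (F1). Since also
$|A_n|\le\|Df_{n-1}\|\,|A_{n-1}|$, we obtain
\[
K(A_n)\le Y K(A)+\sum_{k=0}^{n-1}Y_k|A_k|,
\]
with nonnegative $Y,Y_k$ whose means are at most $C$. For $n=1$ this is the
first assertion. For \eqref{drift}, divide by $\min(a(A_n),b(A_n))$, raise to
the power $\alpha$, and estimate each term by Cauchy--Schwarz and
\eqref{neg}. The first term gives $Ce^{-cn}R(A)^\alpha$, and the $k$-th term
of the sum gives $Ce^{-c(n-k)}$.
\end{proof}

\section{Two shears.}\label{ScShear}

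Let $\chi$ be a smooth periodic function of zero mean. Put
\[
S(x,y)=(x+\Lambda\chi(y),y),\qquad T(x,y)=(x,y+\Lambda\psi(x)),\qquad
g_\Lambda=T\circ S .
\]
Proposition~\ref{PrSupport} applies to $g_\Lambda$. Write
$a_\chi(A)=\int_A|d\chi(y)|$. We take $\chi=\psi$ except in the next lemma
and in Section~\ref{SsStrict}.

\begin{lemma}\label{LmCross}
Let $\delta>0$. For every sufficiently large $\Lambda$ there is a
$C^1$-neighborhood of $g_\Lambda$ in which, for all families $A$ and $B$,
\[
I(gA,B)\ge\Lambda^2\big(a_\chi(A)-\delta K(A)\big)_+
\big(b(B)-\delta K(B)\big)_+ .
\]
\end{lemma}

\begin{proof}
Choose the neighborhood so that a lift of $T^{-1}g$ to the plane is within
$1/10$ of $S$. Fix $\eta<1/10$. Cut the curves of $A$ into pieces on which
length plus total curvature is at most $\eta$. The number of pieces,
integrated over $A$, is at most $K(A)/\eta$.

On a piece $\gamma$ the derivative of $\chi(y)$ with respect to arclength
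oscillates by at most $C\eta$. So the increment of $\chi(y)$ along $\gamma$
has absolute value at least $a_\chi(\gamma)-C\eta|\gamma|$. Hence a lift of
$T^{-1}g\gamma$ stays in a horizontal strip of height $1$, and its endpoints
differ horizontally by an amount
\[
X\ge\Lambda\big(a_\chi(\gamma)-C\eta|\gamma|\big)-1 .
\]
Cut $B$ in the same way. For a piece $\gamma'$, a lift of $T^{-1}\gamma'$
stays in a vertical strip of width $1$, and its endpoints differ vertically
by $X'\ge\Lambda(b(\gamma')-C\eta|\gamma'|)-1$.

Translate the second lift by a vector of $\Z^2$, so that the two strips meet
in a unit square. For at least $(X-2)_+(X'-2)_+$ translates, the first lift
crosses this square horizontally, the second crosses it vertically, and the
square contains no endpoint. Each such translate gives an intersection, and
different translates give different pairs of parameters.

Sum over the pieces and use $I(gA,B)=I(T^{-1}gA,T^{-1}B)$. This proves the
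lemma with $\delta=C\eta+3/(\eta\Lambda)$, which can be made as small as we
like.
\end{proof}

In the rest of this section $\vf,\vf'$ are independent copies of $\vf_1$,
$A'=\vf A$, and $B'=(\vf')^{-1}B$.

\begin{lemma}\label{LmMean}
Let $\delta>0$. For every sufficiently large $\Lambda$ there is a
$C^1$-neighborhood of $g_\Lambda$ in which, for all area-preserving $g$ and
all $A,B$,
\[
\EXP I(gA',B')\le\Lambda^2\big(\EXP a(A')\,\EXP b(B')+\delta|A||B|\big).
\]
\end{lemma}

\begin{proof}
Normalize $|A|=|B|=1$. Let $p'_B$ be the density of $\EXP\ell_{B'}$. Apply
Lemma~\ref{LmRice} to $A$ and $g^{-1}B'$, average over $\vf'$, and change
variables. The left-hand side is then at most
\[
\int p_A(z,v)\,p'_B(gz,w)\,|Dg(z)v\wedge w|\,dz\,dv\,dw .
\]
The densities are bounded in $C^1$. So this expression is continuous in $g$,
uniformly in $A$ and $B$, and we may assume that $g=g_\Lambda$.

Use $(x,y)=Sz$ as the variable of integration. We have
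\[
|Dg\,v\wedge w|=|DS\,v\wedge DT^{-1}w|
=\Lambda^2|\psi'(y)v_2|\,|\psi'(x)w_1|+O(\Lambda).
\]
Thus the integral equals $\Lambda^2W_\Lambda+O(\Lambda)$, where
\begin{gather*}
W_\Lambda=\int F_1(x-\Lambda\psi(y),y)\,F_2(x,y+\Lambda\psi(x))\,dx\,dy,\\
F_1=|\psi'(y)|\int p_A\,|v_2|\,dv,\qquad
F_2=|\psi'(x)|\int p'_B\,|w_1|\,dw .
\end{gather*}
Note that $\int F_1=\EXP a(A')$ and $\int F_2=\EXP b(B')$. It remains to show
that $W_\Lambda\to\int F_1\int F_2$ uniformly.

The functions $F_1,F_2$ range over a compact subset of $C(\T^2)$. So it is
enough to consider exponentials, with frequencies $(k_1,k_2)$ and
$(l_1,l_2)$. For these,
\[
W_\Lambda=\int e^{2\pi i((k_1+l_1)x+l_2\Lambda\psi(x))}dx
\int e^{2\pi i((k_2+l_2)y-k_1\Lambda\psi(y))}dy .
\]
If $l_2\ne0$ or $k_1\ne0$, this tends to zero by stationary phase. If
$l_2=k_1=0$, it equals $\int F_1\int F_2$.
\end{proof}

\begin{proposition}\label{PrRankOne}
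For all $R_0$ and $\eta>0$ there are $\Lambda$ and a set $\cG$ of
area-preserving diffeomorphisms with $\PROB\{\vf_1\in\cG\}>0$ and the
following property. If $g\in\cG$ and $R(A),R(B)\le R_0$, then
\[
\PROB\left\{\Big|\ln\frac{I(gA',B')}{\Lambda^2a(A')\,b(B')}\Big|>\eta\right\}
\le\eta .
\]
\end{proposition}

\begin{proof}
Normalize $|A|=|B|=1$, and let $\cG$ be a neighborhood in which
Lemmas~\ref{LmCross} and \ref{LmMean} hold with a small $\delta$. Put
$X=\Lambda^{-2}I(gA',B')$ and $Y=a(A')b(B')$. Lemma~\ref{LmCross} gives
\[
(Y-X)_+\le\delta\big(K(A')\,b(B')+a(A')\,K(B')\big).
\]
By Lemma~\ref{LmCurv} and independence, the right-hand side has mean at most
$C\delta R_0$. Lemma~\ref{LmMean} gives $\EXP(X-Y)\le\delta$. Hence
$\EXP|X-Y|\le C\delta R_0$. Finally $\EXP Y^{-2\alpha}\le C$ by \eqref{neg}.
So $X/Y$ is close to $1$ in probability when $\delta$ is small.
\end{proof}

\section{Loss of memory. Proof of Theorem \ref{ThPattern}.}\label{ScMemory}

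\begin{proposition}\label{PrCross}
For any families $A^1,A^2,B^1,B^2$,
\[
\frac{I(\vf_nA^1,B^1)\,I(\vf_nA^2,B^2)}{I(\vf_nA^1,B^2)\,I(\vf_nA^2,B^1)}
\to1
\]
in probability. In particular, all four numbers are positive with probability
tending to one. The convergence is uniform over families with $R\le R_0$.
\end{proposition}

\begin{proof}
Fix $\eta>0$. Consider the $N=\lfloor n/3\rfloor$ periods $[k,k+3]$ with $k$
divisible by $3$. To each period attach the four families $\vf_{0,k}A^i$ and
$\vf_{k+3,n}^{-1}B^j$. They are independent of the flow in that period. By
\eqref{drift} there is $R_1$, depending only on $R_0$ and $\eta$, such that
each of them has $R\le R_1$ with probability at least $1-\eta$.

Take $\cG$ from Proposition~\ref{PrRankOne} for $R_1$ and $\eta$. Call a
period \emph{marked} if its middle map $f_{k+1}$ lies in $\cG$. The marks are
independent and have a common probability $p>0$. Call a marked period
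\emph{successful} if the logarithm in Proposition~\ref{PrRankOne} is at most
$\eta$ in absolute value for all four pairs $(i,j)$. Here $\vf=f_k$,
$g=f_{k+1}$ and $\vf'=f_{k+2}$. Given that a period is marked, it fails with
probability at most $8\eta$.

The mean number of marked periods that fail is thus at most $8\eta pN$. With
probability tending to one there are at least $pN/2$ marks. By Markov's
inequality, a successful period exists with probability at least
$1-16\eta-o(1)$.

Intersection numbers can be computed at any time, so we compute them in a
successful period. The factors $\Lambda^2$, $a$ and $b$ cancel in the
cross-ratio. Hence its logarithm is at most $4\eta$ in absolute value.
\end{proof}

By conditioning, Proposition~\ref{PrCross} extends to random families that
are independent of the flow on $[0,n]$, provided that their values of $R$ are
tight. We shall use it in this form.

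\begin{proof}[Proof of Theorem \ref{ThPattern}]
For $m>n$ apply Proposition~\ref{PrCross} to $A^1=A$, $A^2=U$, $B^1=U$ and
$B^2=\vf_{n,m}^{-1}U$. The values $R(B^2)$ are tight by \eqref{drift}. By
\eqref{U} the cross-ratio is the quotient of $|A_n|/Z_n$ and $|A_m|/Z_m$.
Hence $\ln(|A_n|/Z_n)$ is Cauchy in probability. This proves (a), for every
family $A$.

Taking $A^1=A$, $B^1=B$ and $A^2=B^2=U$, we get
\begin{equation}\label{product}
\frac{Z_n\,I(A_n,B)}{|A_n|\,|\vf_n^{-1}B|}\to\frac1{|U|}=\frac2\pi ,
\end{equation}
which is (c).

By (a) for the backward flow, $|\vf_{-n,0}^{-1}B|/Z_{-n,0}$ converges in
probability. So \eqref{product}, applied on $[-n,0]$, shows that
$I(\vf_{-n,0}A,B)/|\vf_{-n,0}A|$ converges to a limit independent of $A$. By
\eqref{crofton} and the density of the span of the $F_B$, the normalized
length measure of $\vf_{-n,0}A$ converges in probability. Its limit
$\nu_\omega$ depends only on the past and not on $A$. Shifting time by $n$
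gives (b).
\end{proof}

\section{Growth of the length. Proof of Theorem \ref{ThGrowth}.}
\label{ScGrowth}

\subsection{Almost additivity}

Put $D_L=\prod_{k=0}^{L-1}\|Df_k\|$. By (F1) there is $C_1$ such that
$\PROB\{D_L>e^{C_1L}\}\le e^{-L}$. Note that $f_k$ and $f_k^{-1}$ change
lengths by a factor of at most $\|Df_k\|$.

\begin{lemma}\label{LmLower}
For all $A,B$ and all $L\ge1$,
\[
\PROB\big\{I(A_L,B)<|A||B|/D_L\big\}
\le C\big(R(A)^\alpha+R(B)^\alpha\big)e^{-cL}.
\]
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Write $B_k=\vf_{k,L}^{-1}B$. Fix a large
integer $m$, let $N=\lfloor(L-2)/m\rfloor$, and put
\[
V_j=1+R^*(A_{jm})^\alpha,\qquad V'_j=1+R^*(B_{jm+1})^\alpha .
\]
By \eqref{drift}, the sequence $V_j$ satisfies the hypothesis of
Lemma~\ref{LmDrift} in Appendix~\ref{AppLD}. The constant $C_0$ there does
not depend on $m$, and $\eps=Ce^{-cm}$. The same holds for $V'_j$ read in
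reverse order.

Call $j\in\{1,\dots,N\}$ \emph{forward bad} if $V_j>C_0/\eps$, and
\emph{backward bad} if $V'_j>C_0/\eps$. For $m$ large enough, there are at
most $N/10$ indices of each kind, outside an event of probability
$C(R(A)^\alpha+R(B)^\alpha)e^{-N}$.

By Lemma~\ref{LmCross} there is a set $\cG$ with
$p=\PROB\{\vf_1\in\cG\}>0$ such that
$I(g\tilde A,\tilde B)\ge|\tilde A||\tilde B|$ whenever $g\in\cG$ and
$R^*(\tilde A)^\alpha,R^*(\tilde B)^\alpha\le C_0/\eps$. Let $\zeta_j$ be the
indicator of $f_{jm}\in\cG$. Consider the sum of $\zeta_j-p$ over all $j$,
over the forward bad $j$, and over the backward bad $j$. These are
martingales with bounded increments, the last one in reversed time. By
Azuma's inequality all three are at most $pN/10$ in absolute value, except
with probability $Ce^{-cN}$.

Outside these events, at least $0.9pN$ indices have $\zeta_j=1$, and at most
$0.4pN$ of them are bad. For any remaining index, with $k=jm$,
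\[
I(A_L,B)=I(f_kA_k,B_{k+1})\ge|A_k|\,|B_{k+1}|\ge|A||B|/D_L .\qedhere
\]
\end{proof}

\begin{proposition}\label{PrCompare}
For all $A$, $n\ge1$ and $t\ge0$,
\[
\PROB\left\{\Big|\ln\frac{|A_n|}{|A|Z_n}\Big|>t\right\}
\le CR(A)^\alpha e^{-ct}.
\]
\end{proposition}

\begin{proof}
Let $L\ge1$. If $n\le L$, the ratio lies between $D_L^{-2}$ and $D_L^2$.

Suppose $n>L$, and put $B=\vf_{L,n}^{-1}U$. Then $|A_n|=I(A_L,B)$,
$|B|\ge|U|Z_n/D_L$, and $\EXP R(B)^\alpha\le C$. By Lemma~\ref{LmLower} the
ratio is at least $D_L^{-2}$, except with probability $CR(A)^\alpha e^{-cL}$.
In the other direction, (F2) gives
\begin{equation}\label{anneal}
\EXP\big(|A_n|\;\big|\;\vf_{1,n}\big)\le C|A|\,Z_{1,n},
\end{equation}
and $Z_{1,n}\le D_LZ_n$. So the ratio is at most $e^LD_L$, except with
probability $Ce^{-L}$.

In both cases take $L$ to be a small multiple of $t$.
\end{proof}

Apply Proposition~\ref{PrCompare} on the interval $[n,n+m]$ with
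$A=\vf_nU$, and use \eqref{drift}. We find that the defects
\[
\ln Z_{n+m}-\ln Z_n-\ln Z_{n,n+m}
\]
have exponential tails, uniformly in $n$ and $m$.

We now use a theorem of Mathieu and Sisto \cite[Sections 3 and 4]{MS}. Let
$Q_n$ be a square integrable function of the first $n$ terms of an i.i.d.\
sequence, and suppose that the defects $Q_{n+m}-Q_n-Q_m\circ\tau^n$ are
bounded in $L^2$. Then there are $h$ and $\sigma\ge0$ such that
$\EXP Q_n-nh$ is bounded, $\Var Q_n/n\to\sigma^2$, and
$(Q_n-nh)/\sqrt n\Rightarrow N(0,\sigma^2)$. We apply this to $Q_n=\ln Z_n$.
In particular,
\begin{equation}\label{mean}
|\EXP\ln Z_n-nh|\le C .
\end{equation}

Chebyshev's inequality and the Borel--Cantelli lemma give $\ln Z_n/n\to h$
almost surely along squares. The gaps between squares are controlled by the
strong law for $\ln\|Df_k\|$, so the convergence holds along all integers.
Proposition~\ref{PrCompare} transfers this limit and the central limit
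theorem to $|\vf_n\gamma|$. It remains to show that $h>\lambda_1$ and
$\sigma>0$.

\subsection{Comparison with the Lyapunov exponent}\label{SsStrict}

Put
\[
\Delta(f)=\ln Z(f)-\int\ln\|Df(x)\|\,dx+1 .
\]
By \eqref{basic} and Jensen's inequality, $\Delta\ge0$. By subadditivity,
$\EXP\int\ln\|D\vf_n(x)\|\,dx\ge n\lambda_1$. So \eqref{mean} gives
\[
0\le\EXP\Delta(\vf_n)\le n(h-\lambda_1)+C .
\]
It suffices to show that $\EXP\Delta(\vf_n)$ is unbounded.

Choose smooth periodic functions $\chi_1,\chi_2$ of zero mean, each constant
on some interval of length $1/10$, with $|\chi_1'|+|\chi_2'|\ge|\psi'|$. For
$1\le k\le n-2$ put $A_k=\vf_kU$ and $B_{k+1}=\vf_{k+1,n}^{-1}U$. By
\eqref{drift} there is a constant $R_0$ such that both families have
$R^*\le R_0$ with probability at least $1/2$. Hence, for one of the functions
$\chi=\chi_1,\chi_2$ and for a set $\mathcal K$ containing at least half of
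the indices $k$, the event
\[
E_k=\big\{a_\chi(A_k)\ge K(A_k)/(2R_0),\ \ b(B_{k+1})\ge K(B_{k+1})/R_0\big\}
\]
has probability at least $1/4$. This event is independent of $f_k$.

Fix a large $\Lambda$. Let $\cG$ be a small $C^1$-neighborhood of the map
$g_\Lambda$ built from $\chi$, in which Lemma~\ref{LmCross} holds with
$\delta=1/(4R_0)$. Put $p=\PROB\{\vf_1\in\cG\}$. Let $N$ count the
$k\in\mathcal K$ with $f_k\in\cG$, and let $N'$ count those for which $E_k$
also holds. Then $\EXP N'\ge p\,\#\mathcal K/4$. For large $n$ we have
$\EXP N'^2\le\EXP N^2\le2(p\,\#\mathcal K)^2$. Therefore
$\PROB\{N'>0\}\ge1/32$.

If $k$ is counted by $N'$, Lemma~\ref{LmCross} and \eqref{U} give
$Z_n\ge c\Lambda^2Z_kZ_{k+1,n}$. On the other hand, $S$ is a translation on a
strip of area $1/10$, so
\[
\int\ln\|Df_k(x)\|\,dx\le\tfrac{19}{10}\ln\Lambda+C .
\]
The functional $\int\ln\|Df(x)\|\,dx$ is subadditive under composition.
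Hence $\Delta(\vf_n)\ge\frac1{10}\ln\Lambda-C$ whenever $N'>0$, with $C$
independent of $\Lambda$. Since $\Lambda$ is arbitrary, $\EXP\Delta(\vf_n)$
is unbounded, and $h>\lambda_1$.

\subsection{Positivity of the variance}

Let $n=k(L+1)$. Divide $[0,n]$ into $k$ blocks $[s,s+L]$, each followed by
one further step. By Proposition~\ref{PrSupport}, the event
$\|D\vf_{s,s+L}\|\le2$ has a probability $p>0$. Apply \eqref{anneal} to the
step after the block, and then Jensen's inequality and \eqref{mean}. On this
event we get
\[
\EXP(\ln Z_n\mid\vf_{s,s+L})\le\EXP\ln Z_s+\EXP\ln Z_{s+L+1,n}+C
\le\EXP\ln Z_n-Lh+C .
\]
Fix $L$ with $Lh\ge C+1$. Then this conditional expectation has variance at
least $p$. The $k$ centered conditional expectations are projections of
$\ln Z_n$ onto mutually orthogonal subspaces of $L^2$. So
$\Var\ln Z_n\ge kp$, and $\sigma>0$. Theorem~\ref{ThGrowth} is proved. \qed

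\section{Construction of the measure.}\label{ScMeasure}

Let $s<t$, and let $A,B$ be fixed families. The number $I(\vf_{s,t}A,B)$
counts the trajectories $(x_k)$ that lie on $A$ at time $s$ and on $B$ at
time $t$. It is almost surely finite by Lemma~\ref{LmRice}. When it is
positive, let $m^{A,B}_{s,t}$ be the corresponding probability measure on
trajectories.

Two cases will be used later. By \eqref{U}, under $m^{\gamma,U}_{0,n}$ the
point $x_n$ is uniformly distributed on $\vf_n\gamma$. Under $m^{U,U}_{0,n}$
the point $x_0$ has density $Z_n^{-1}\int J_{0,n}(x,v)\,dv$.

\begin{lemma}\label{LmGibbs}
(a) As $s\to-\infty$ and $t\to\infty$, the law of $x_0$ under $m^{A,B}_{s,t}$
converges in probability to a measure $\mu_\omega$ that does not depend on
$A,B$. The family $\mu=(\mu_\omega)$ is invariant.

\noindent (b) For continuous $u,u'$ the covariance of $u(x_j)$ and $u'(x_k)$
under $m^{A,B}_{s,t}$ tends to zero in probability as $k-j\to\infty$,
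uniformly in $s<j<k<t$.
\end{lemma}

\begin{proof}
Write $A_j=\vf_{s,j}A$ and $B_k=\vf_{k,t}^{-1}B$. For a square $E$ let
$A_j^E$ be the part of $A_j$ inside $E$. Then
\[
K(A_j^E)\le K(A_j)+I(A_j,\partial E).
\]
By Lemma~\ref{LmRice}, the conditional mean of the last term given $A_{j-1}$
is at most $C|A_{j-1}|$. Together with \eqref{drift}, this shows that
$R(A_j+A_j^E)$ is tight, uniformly in $j>s$. Moreover,
\[
1+m^{A,B}_{s,t}\{x_j\in E\}=\frac{I(A_j+A_j^E,B_j)}{I(A_j,B_j)} .
\]

Let $t'\ge t$, and let $B'$ be another family. Apply
Proposition~\ref{PrCross} on $[0,t]$ to $A_0+A_0^E$ and $A_0$ on one side,
and to $B$ and $\vf_{t,t'}^{-1}B'$ on the other. It shows that replacing
$(B,t)$ by $(B',t')$ changes the probability of $\{x_0\in E\}$ by an amount
that tends to zero in probability as $t\to\infty$. This holds uniformly in
$s<0$ and $t'\ge t$. By time reversal the same is true for $(A,s)$.

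Continuous functions are uniform limits of step functions on squares. So the
laws of $x_0$ are Cauchy in probability, and their limit is independent of
$A,B$. The map $\vf_1$ takes the law of $x_0$ to the law of $x_1$, and the
latter converges to $\mu_{\tau\omega}$. This proves (a).

For (b), apply Proposition~\ref{PrCross} on $[j,k]$ to $A_j+A_j^E$ and $A_j$
on one side, and to $B_k+B_k^{E'}$ and $B_k$ on the other. The cross-ratio is
the mean of $(1+1_E(x_j))(1+1_{E'}(x_k))$ divided by the product of the means
of the two factors. So the covariance of the indicators tends to zero, and
(b) follows by approximation.
\end{proof}

Lemma~\ref{LmGibbs} gives properties (a) and (b) of Theorem~\ref{ThMain}. We
also need a law of large numbers. Call $\Psi(\omega,x)=c(\omega)u(x)$ a
\emph{test function} if $u$ is continuous, $c$ depends only on the increments
of the noise in a bounded interval $[-q,q]$, and $|c|,|u|\le1$. Put
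$\mu(\Psi)=\EXP\int\Psi\,d\mu_\omega$. Test functions separate invariant
measures.

\begin{lemma}\label{LmLLN}
For every test function,
\[
\EXP\int\Big|\frac1n\sum_{j=0}^{n-1}\Psi(\tau^j\omega,x_j)-\mu(\Psi)\Big|
\,dm^{U,U}_{0,n}\to0 .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{LmGibbs}(b), the variance of the average under $m^{U,U}_{0,n}$
tends to zero in mean. By Lemma~\ref{LmGibbs}(a) and stationarity, the mean
of the average differs from
$n^{-1}\sum_j\int\Psi(\tau^j\omega,x)\,d\mu_{\tau^j\omega}(x)$ by $o(1)$ in
$L^1$. The last expression converges to $\mu(\Psi)$ by the ergodic theorem.
\end{proof}

\section{Entropy of $\mu$.}\label{ScEntropy}

\begin{proposition}\label{PrEntropy}
We have $h_\mu\ge h$.
\end{proposition}

We use Yomdin's lemma \cite{Yo,Gr} in the following form. Call a map
$[0,1]\to\R^2$ \emph{$r$-bounded} if its derivatives of orders $1,\dots,r$
have norm at most $1$. Let $\gamma$ be $r$-bounded. Let the derivatives of
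$f:\R^2\to\R^2$ of orders $1,\dots,r$ be bounded by $M\ge1$, and let $D$ be a
unit disc. Then $(f\circ\gamma)^{-1}D$ is covered by the images of at most
$C_rM^{1/r}$ maps $\rho:[0,1]\to[0,1]$ such that each
$f\circ\gamma\circ\rho$ is $r$-bounded. The constant $C_r$ depends only on
$r$.

\begin{proof}
Fix a straight segment $\gamma$, integers $r,L$, and $\delta>0$. Let $\cP$ be
a grid of squares of diameter less than $\delta$. Translating the grid, we
may assume that $\mu_\omega(\partial\cP)=0$ almost surely. Put
\[
M_k=\max_{1\le j\le r}\delta^{j-1}\|D^j\vf_{kL,(k+1)L}\|\ge1 .
\]

Let $n$ be a multiple of $L$, and let $E$ be an element of $\cP_{0,n}$. Lift
to the plane and rescale it by $1/\delta$. The image of an $r$-bounded piece
under the $k$-th block map meets at most $C(1+\delta M_k)$ lifts of a given
square of $\cP$. Applying Yomdin's lemma once for each block, we find that
the length of $\vf_n(\gamma\cap E)$ is at most $e^{\Theta_n}$, where
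\[
\Theta_n=C(\delta)+\sum_{k<n/L}\ln\big(CC_r(1+\delta M_k)M_k^{1/r}\big).
\]
As $\delta\to0$, we have $\EXP\ln(1+\delta M_0)\to0$ and
$\EXP\ln M_0\to\EXP\ln\|D\vf_L\|\le CL$, by (F1). Given $\eps>0$, choose
first $r$, then $L$, and then $\delta$, so that
$\EXP\Theta_n\le\eps n+C(\delta)$.

Let $m_n$ be the law of $x_0$ under $m^{\gamma,U}_{0,n}$. Every element of
$\cP_{0,n}$ has $m_n$-measure at most $e^{\Theta_n}/|\vf_n\gamma|$. By
\eqref{mean} and Proposition~\ref{PrCompare},
\[
\EXP\,\Ent_{m_n}(\cP_{0,n})\ge n(h-\eps)-O(1).
\]
On the other hand, for each fixed $q$,
\[
\Ent_{m_n}(\cP_{0,n})\le\sum_{i=0}^{\lfloor n/q\rfloor-1}
\Ent_{m_n}(\cP_{iq,iq+q-1})+q\ln\#\cP .
\]
The cells of $\cP_{0,q-1}$ have $\mu_\omega$-null boundaries. By
Lemma~\ref{LmGibbs}(a) and stationarity, the mean of the $i$-th term
therefore tends to $\EXP\,\Ent_{\mu_\omega}(\cP_{0,q-1})$ when $iq$ and
$n-iq$ tend to infinity. Hence
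$q^{-1}\EXP\,\Ent_{\mu_\omega}(\cP_{0,q-1})\ge h-\eps$ for every $q$, and
$h_\mu\ge h-\eps$.
\end{proof}

\section{Proof of Theorem \ref{ThMain}.}\label{ScUnique}

Let $\mu'$ be an invariant measure that is ergodic for the skew product
$(\omega,x)\mapsto(\tau\omega,\vf_1x)$. We show that $h_{\mu'}\le h$, with
strict inequality if $\mu'\ne\mu$. Write $x_k=\vf_kx$ and
\[
B_n(x,\delta)=\{z:\operatorname{dist}(z_k,x_k)\le\delta
\text{ for }0\le k\le n\}.
\]

\subsection{Entropy produces length}

The next lemma is a localized version of the estimates of \cite{Pr,Ne1}.

\begin{lemma}\label{LmBowen}
Let $\eps>0$. For $\mu'$-almost every $(\omega,x)$ and all large $n$,
\[
\int_{B_n(x,e^{-\eps n})}\|D\vf_n(z)\|\,dz\ge e^{-14\eps n}.
\]
\end{lemma}

\begin{proof}
By Oseledets' theorem there is a basis $e^s,e^u$ at $x$ whose images grow
with exponents $-\lambda$ and $\lambda$, where $\lambda\ge0$. Let
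$e^s_k,e^u_k$ be the normalized images at time $k$, and let $s_k,u_k$ be the
dual linear functionals. Since area is preserved, the angle between $e_k^s$
and $e_k^u$ is not exponentially small. So for large $n$ and all
$0\le j\le k\le n$, each of
\[
\|s_k\|,\quad\|u_k\|,\quad|D\vf_{j,k}e^s_j|,\quad
|(D\vf_{j,k})^{-1}e^u_k|,\quad\|D^2f_k\|
\]
is at most $e^{\eps n}$. Here the first derivatives are taken along the orbit
of $x$, and the last bound follows from (F1).

A sequence $x_k+y_k$ is an orbit exactly when
$y_{k+1}=Df_k(x_k)y_k+N_k(y_k)$, where the remainder satisfies
$|N_k(y)|\le e^{\eps n}|y|^2$. Let $|t_1|,|t_2|\le e^{-6\eps n}$. An orbit
with $s_0(y_0)=t_1$ and $u_n(y_n)=t_2$ is given by any solution of
\begin{align*}
y_k={}&t_1D\vf_{0,k}e^s_0+\sum_{j<k}s_{j+1}(N_j(y_j))\,D\vf_{j+1,k}e^s_{j+1}\\
&+t_2(D\vf_{k,n})^{-1}e^u_n
-\sum_{k\le j<n}u_{j+1}(N_j(y_j))\,(D\vf_{k,j+1})^{-1}e^u_{j+1}.
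\end{align*}
If all $|y_j|\le e^{-4\eps n}$, the right-hand side has norm at most
$(n+2)e^{-5\eps n}\le e^{-4\eps n}$. So a solution exists by Brouwer's
theorem.

Thus the image of $B_n(x,e^{-\eps n})$ under the map
$z\mapsto(s_0(z-x),u_n(z_n-x_n))$ contains a square of area at least
$e^{-12\eps n}$. The Jacobian of this map is at most
$e^{2\eps n}\|D\vf_n(z)\|$. The area formula completes the proof.
\end{proof}

The entropy $h_{\mu'}$ is finite by Ruelle's inequality \cite{KL}. The
Brin--Katok formula for random maps \cite{Zh} states that $\mu'$-almost
everywhere
\[
\lim_{\delta\to0}\liminf_{n\to\infty}-\frac1n\ln\mu'_\omega(B_n(x,\delta))
=h_{\mu'} .
\]

\begin{lemma}\label{LmEntLength}
Let $G_n\subset\T^2$ be random sets. Suppose that for every $\eps>0$ and
$\mu'$-almost every $(\omega,x)$ we have $B_n(x,e^{-\eps n})\subset G_n$ for
all large $n$. Suppose also that, for a constant $h'$, almost surely
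\[
\liminf_{n\to\infty}\frac1n\ln\int_{G_n}\|D\vf_n(z)\|\,dz\le h' .
\]
Then $h_{\mu'}\le h'$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. We can choose $\delta$ and $n_0$ with the following property.
With positive probability there is a set $Y_\omega$ with
$\mu'_\omega(Y_\omega)\ge1/2$ such that, for $x\in Y_\omega$ and $n\ge n_0$,
the inclusion in the hypothesis holds, Lemma~\ref{LmBowen} holds, and
$\mu'_\omega(B_n(x,\delta))\le e^{-n(h_{\mu'}-\eps)}$.

Take a maximal subset of $Y_\omega$ in which no point lies in the set
$B_n(\cdot,\delta)$ of another. These sets cover $Y_\omega$, so the subset
has at least $\frac12e^{n(h_{\mu'}-\eps)}$ points. For large $n$ the sets
$B_n(x,e^{-\eps n})$ around these points are disjoint and lie in $G_n$. Hence
$h'\ge h_{\mu'}-15\eps$.
\end{proof}

Taking $G_n=\T^2$ and using \eqref{basic}, we get $h_{\mu'}\le h$.

\subsection{Atypical orbits carry little length}

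Suppose $\mu'\ne\mu$. Choose a test function $\Psi$ with
$\mu'(\Psi)-\mu(\Psi)=4\eta>0$, and put
\[
G_n=\Big\{x:\frac1n\sum_{j=0}^{n-1}\Psi(\tau^j\omega,x_j)
\ge\mu(\Psi)+3\eta\Big\}.
\]
By the ergodic theorem for $\mu'$ and the uniform continuity of $u$, these
sets satisfy the first hypothesis of Lemma~\ref{LmEntLength}.

Let $n=k(L+1)$. Consider the blocks $[t_i,t_i+L]$, where $t_i=i(L+1)$ and
$0\le i<k$. Call the $i$-th block \emph{bad} for $x$ if
\[
\sum_{j=t_i+q}^{t_i+L-q-1}\big(\Psi(\tau^j\omega,x_j)-\mu(\Psi)\big)>\eta L .
\]
This condition depends only on $x_{t_i}$ and on the noise inside the block.
Let $N(x)$ be the number of bad blocks.

For large $L$, a block that is not bad, together with the following step,
contributes at most $2\eta(L+1)$ to the full centered sum. A bad one
contributes at most $2(L+1)$. Hence $N\ge\eta k/2$ on $G_n$.

Put $Z^{(i)}=Z_{t_i,t_i+L}$. Let $\beta_i$ be the probability that the $i$-th
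block is bad under $m^{U,U}_{t_i,t_i+L}$. The pairs $(Z^{(i)},\beta_i)$ are
independent and identically distributed. By Lemma~\ref{LmLLN}, $\beta_0\to0$
in probability as $L\to\infty$.

Condition on the noise inside all the blocks, and apply (F2) with $p=1$ to
each of the remaining steps. For every $M>0$ this gives
\[
\EXP\Big(\int J_{0,n}\,e^{MN}d\xi\ \Big|\ \text{blocks}\Big)
\le\prod_{i=0}^{k-1}CZ^{(i)}(1+e^M\beta_i).
\]
By Markov's inequality and the Borel--Cantelli lemma, almost surely the
integral is at most $k^2$ times this product for all large $k$. Now use the
strong law of large numbers, \eqref{basic} and \eqref{mean}. Almost surely,
\begin{multline*}
\limsup_{k\to\infty}\frac1k\ln\int_{G_n}\|D\vf_n(z)\|\,dz\\
\le(L+1)h+C_2+\EXP\ln(1+e^M\beta_0)-\frac{\eta M}2 .
\end{multline*}
The essential point is that $C_2$ depends on neither $L$ nor $M$. Choose $M$
with $\eta M/2\ge C_2+2$. Then choose $L$ so large that
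$\EXP\ln(1+e^M\beta_0)\le1$. Lemma~\ref{LmEntLength} gives
\[
h_{\mu'}\le h-\frac1{L+1}<h .
\]

\subsection{End of the proof}

The ergodic components of an invariant measure are again invariant measures
over the same noise, and its entropy is the average of theirs \cite{KL}. We
have shown that every ergodic measure has entropy at most $h$, and that
equality is possible only for $\mu$. So every invariant measure has entropy
at most $h$, and any measure of entropy $h$ equals $\mu$. By
Proposition~\ref{PrEntropy}, $h_\mu=h$, and $\mu$ is ergodic.

It remains to prove (c). The flow preserves area, so the absolutely
continuous part of $\mu$ is invariant. If it were nonzero, ergodicity would
make $\mu$ absolutely continuous. Its top exponent would then be $\lambda_1$,
and Ruelle's inequality would give $h\le\lambda_1$. This contradicts
Theorem~\ref{ThGrowth}. \qed

\appendix

\section{Controllability.}\label{AppControl}

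Here we prove Proposition~\ref{PrSupport}. For related density results see
\cite{BT,AK}. Let $G$ be the group generated by the flows of
$X_1,\dots,X_d$. Let $C^\infty_0$ and $L^2_0$ be the spaces of functions on
$\T^2$ with zero mean. Let $\mathcal E\subset C^\infty_0$ be the closed
linear span of the functions $H_k\circ g$ with $g\in G$ and $1\le k\le d$. It
is nonzero and $G$-invariant.

\begin{lemma}\label{LmDense}
We have $\mathcal E=C^\infty_0$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection of $L^2(\T^2)$ onto the closure of
$\mathcal E$. It commutes with $G$. So its Schwartz kernel is annihilated by
the fields $(X_k,X_k)$ and by their brackets. By (B), the kernel equals a
constant $\kappa_0$ on the complement of the diagonal, which is connected.

Put $\Pi'u=\Pi u-\kappa_0\int u$. This operator is bounded on $L^2$, and
$\langle\Pi'u,u'\rangle=0$ for smooth functions with disjoint supports. By
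approximation the same holds for indicators of disjoint rectangles. Hence
$\Pi'1_E=1_E\,\Pi'1=-\kappa_01_E$ for every rectangle $E$. So $\Pi$ acts as a
scalar on $L^2_0$. Being a nonzero projection, it is the identity there.
Thus $\mathcal E$ is dense in $L^2_0$.

The values at any point of the fields $g_*X_k$, with $g\in G$ and
$1\le k\le d$, span the tangent plane. Indeed, their span contains the values
of all iterated brackets, and (A) applies. By compactness, finitely many of
these fields $Y_1,\dots,Y_r$ span at every point. Their flows lie in $G$.

Put $g(t)=e^{t_1Y_1}\circ\dots\circ e^{t_rY_r}$. For small $t$ the map
$t\mapsto g(t)x$ is a submersion for every $x$. If $\rho$ is a smooth
probability density supported near $0\in\R^r$, the operator
\[
P_\rho u=\int u\circ g(t)\,\rho(t)\,dt
\]
therefore has a smooth kernel. It preserves $\mathcal E$, and
$P_\rho u\to u$ in $C^\infty$ as $\rho$ concentrates at zero.

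Let a distribution $\Phi$ annihilate $\mathcal E$. Then $\Phi\circ P_\rho$ is
a smooth function orthogonal to $\mathcal E$, so it vanishes on $C^\infty_0$.
Hence so does $\Phi$. The Hahn--Banach theorem completes the proof.
\end{proof}

Let $\bar G$ be the $C^1$-closure of $G$. By the Lie--Trotter formula and
continuous dependence, the stream functions whose flows lie in $\bar G$ form
a closed linear subspace of $C^\infty_0$. It contains each $H_k\circ g$,
whose flow is conjugate by $g$ to that of $X_k$. By Lemma~\ref{LmDense},
$\bar G$ contains all Hamiltonian flows, including that of $X_0$.

By the support theorem for stochastic flows \cite[Section 5.7]{Ku}, the
support of $\vf_1$ in the $C^1$ topology contains the time one maps of
$\dot x=X_0+\sum_ku_k(t)X_k$ for all piecewise constant controls. Use large
controls on a short initial interval, and no control afterwards. In this way
we approximate $e^{X_0}\circ g$ for any $g\in G$. So the support contains
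$e^{X_0}\circ\bar G=\bar G$, which proves Proposition~\ref{PrSupport}. \qed

\section{Large deviations.}\label{AppLD}

\begin{lemma}\label{LmDrift}
Let $V_j\ge1$ be adapted to a filtration $\mathcal F_j$, and suppose that
$\EXP(V_{j+1}\mid\mathcal F_j)\le C_0+\eps V_j$. If $\eps$ is small enough in
terms of $C_0$, then
\[
\PROB\big\{\#\{1\le j\le N:V_j>C_0/\eps\}>N/10\big\}\le e^{-N}\,\EXP V_1 .
\]
\end{lemma}

\begin{proof}
Put $r_j=2\eps$ if $V_j>C_0/\eps$, and $r_j=C_0+1$ otherwise. Then
$V_j\prod_{i<j}r_i^{-1}$ is a supermartingale. Since $V_{N+1}\ge1$, Markov's
inequality bounds the probability by $(C_0+1)^N(2\eps)^{N/10}\,\EXP V_1$.
\end{proof}

\begin{thebibliography}{DKK3}

\bibitem[AK]{AK} A. Agrachev, B. Kazandjian, \emph{Approximate
controllability on the group of volume-preserving diffeomorphisms},
arXiv:2601.16939.

\bibitem[AMC]{AMC} M. M. Alvarez, F. J. Muzzio, S. Cerbelli, A. Adrover,
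M. Giona, \emph{Self-similar spatiotemporal structure of intermaterial
boundaries in chaotic flows}, Phys. Rev. Lett. 81 (1998).

\bibitem[Bx]{Bx} P. Baxendale, \emph{Lyapunov exponents and relative entropy
for a stochastic flow of diffeomorphisms}, Probab. Theory Related Fields 81
(1989).

\bibitem[BS]{BS} P. Baxendale, D. Stroock, \emph{Large deviations and
stochastic flows of diffeomorphisms}, Probab. Theory Related Fields 80
(1988).

\bibitem[BLS]{BLS} E. Bedford, M. Lyubich, J. Smillie, \emph{Polynomial
diffeomorphisms of $\mathbb C^2$. IV}, Invent. Math. 112 (1993).

\bibitem[BT]{BT} P. Berger, D. Turaev, \emph{Generators of groups of
Hamiltonian maps}, arXiv:2210.14710.

\bibitem[Bo]{Bo} R. Bowen, \emph{Some systems with unique equilibrium
states}, Math. Systems Theory 8 (1974).

\bibitem[BCS1]{BCS1} J. Buzzi, S. Crovisier, O. Sarig, \emph{Measures of
maximal entropy for surface diffeomorphisms}, Ann. of Math. 195 (2022).

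\bibitem[BCS2]{BCS2} J. Buzzi, S. Crovisier, O. Sarig, \emph{Strong positive
recurrence and exponential mixing for diffeomorphisms}, preprint (2025).

\bibitem[CC]{CC} R. Carmona, F. Cerou, \emph{Transport by incompressible
random velocity fields: simulations and mathematical conjectures}, in
Stochastic Partial Differential Equations: Six Perspectives, AMS, 1999.

\bibitem[CL]{CL} M. Cranston, Y. Le Jan, \emph{Geometric evolution under
isotropic stochastic flow}, Electron. J. Probab. 3 (1998).

\bibitem[CSS]{CSS} M. Cranston, M. Scheutzow, D. Steinsaltz, \emph{Linear
expansion of isotropic Brownian flows}, Electron. Commun. Probab. 4 (1999).

\bibitem[DD]{DD} J. DeWitt, D. Dolgopyat, \emph{Expanding on average
diffeomorphisms of surfaces: exponential mixing}, preprint (2024).

\bibitem[DKK1]{DKK1} D. Dolgopyat, V. Kaloshin, L. Koralov, \emph{Sample path
properties of the stochastic flows}, Ann. Probab. 32 (2004).

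\bibitem[DKK2]{DKK2} D. Dolgopyat, V. Kaloshin, L. Koralov, \emph{A limit
shape theorem for periodic stochastic dispersion}, Comm. Pure Appl. Math. 57
(2004).

\bibitem[DKK3]{DKK3} D. Dolgopyat, V. Kaloshin, L. Koralov, \emph{Hausdorff
dimension in stochastic dispersion}, J. Stat. Phys. 108 (2002),
arXiv:math/0205032.

\bibitem[FK]{FK} H. Furstenberg, H. Kesten, \emph{Products of random
matrices}, Ann. Math. Statist. 31 (1960).

\bibitem[Gr]{Gr} M. Gromov, \emph{Entropy, homology and semialgebraic
geometry}, Ast\'erisque 145--146 (1987).

\bibitem[Ho]{Ho} L. H\"ormander, \emph{Hypoelliptic second order differential
equations}, Acta Math. 119 (1967).

\bibitem[Ki]{Ki} Y. Kifer, \emph{Equilibrium states for random expanding
transformations}, Random Comput. Dynam. 1 (1992).

\bibitem[KL]{KL} Y. Kifer, P.-D. Liu, \emph{Random dynamics}, in Handbook of
Dynamical Systems, vol.~1B, Elsevier, 2006.

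\bibitem[KY]{KY} Y. Kifer, Y. Yomdin, \emph{Volume growth and topological
entropy for random transformations}, Lecture Notes in Math. 1342, Springer,
1988.

\bibitem[Ko]{Ko} O. Kozlovski, \emph{An integral formula for topological
entropy of $C^\infty$ maps}, Ergodic Theory Dynam. Systems 18 (1998).

\bibitem[Ku]{Ku} H. Kunita, \emph{Stochastic Flows and Stochastic
Differential Equations}, Cambridge University Press, 1990.

\bibitem[Ma]{Ma} G. Margulis, \emph{On Some Aspects of the Theory of Anosov
Systems}, Springer, 2004.

\bibitem[MS]{MS} P. Mathieu, A. Sisto, \emph{Deviation inequalities for
random walks}, Duke Math. J. 169 (2020), arXiv:1411.7865.

\bibitem[Ne1]{Ne1} S. Newhouse, \emph{Entropy and volume}, Ergodic Theory
Dynam. Systems 8* (1988).

\bibitem[Ne2]{Ne2} S. Newhouse, \emph{Continuity properties of entropy},
Ann. of Math. 129 (1989).

\bibitem[Pr]{Pr} F. Przytycki, \emph{An upper estimation for topological
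entropy of diffeomorphisms}, Invent. Math. 59 (1980).

\bibitem[SS]{SS} M. Scheutzow, D. Steinsaltz, \emph{Chasing balls through
martingale fields}, Ann. Probab. 30 (2002).

\bibitem[Yo]{Yo} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math.
57 (1987).

\bibitem[Za]{Za} Y. Zang, \emph{Entropy formula for surface diffeomorphisms},
arXiv:2602.10033.

\bibitem[Zh]{Zh} Y. Zhu, \emph{Two notes on measure-theoretic entropy of
random dynamical systems}, Acta Math. Sin. (Engl. Ser.) 25 (2009).

\end{thebibliography}

\end{document}
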